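\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{{\mathbb H}^{n}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\wM}{\widetilde M}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\MinVol}{MinVol}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\qed\medskip}

\begin{document}

\title{An Exponential Volume Gap for Maps to Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

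\section{Introduction.}

This paper concerns the amount of volume needed to change the topology of a closed hyperbolic manifold, under a lower bound on Ricci curvature. Let $N$ be a closed hyperbolic $n$-manifold, $n\geq 3$, let $f:M\rightarrow N$ be a map of degree $d\geq 1$, and let $g$ be a metric on $M$ with
\begin{equation}\label{ric}
Ric_{g}\geq -(n-1)g.
\end{equation}
A fundamental theorem of Besson-Courtois-Gallot \cite{BCG} states that the {\it excess}
$$\vol_{g}M-d\vol N$$
is non-negative, and vanishes only if $f$ is homotopic to a Riemannian covering. It is natural to ask how large the excess must be when $f$ is not homotopic to any smooth covering.

Several results show that the excess cannot then be arbitrarily small. Under sectional curvature bounds, this is due to Bessi\`eres \cite{Be}, and to Connell \cite{Co}, whose additive constant depends on the injectivity radius of $M$. Under \eqref{ric} alone, Bessi\`eres-Besson-Courtois-Gallot \cite{BBCG} proved by a compactness argument that the excess is at least $\eps\, d\vol N$, for some $\eps>0$ depending on $n$ and the diameter of $N$; see also Song \cite{So} for the stability of the underlying entropy inequality. As pointed out in \cite{BBCG}, the examples of Farrell-Jones \cite{FJ} show that $\eps$ must tend to $0$ as $N$ becomes large.

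These results leave open the size of the gap for large $N$. For instance, a connected sum changes $N$ only inside a small ball, and one might expect its cost in volume to be independent of $N$. For lower bounds on scalar curvature, connected sums need not cost anything, cf.\ \cite[\S 1.2]{BBCG}. Our main result is that for Ricci curvature, the cost is exponential in the injectivity radius.

\begin{theorem}\label{main}
For each $n\geq 4$ there are constants $\alpha>0$ and $R_{0}<\infty$, depending only on $n$, with the following property. Let $N$ be a closed hyperbolic $n$-manifold of injectivity radius $R\geq R_{0}$, let $(M,g)$ be a closed $n$-manifold satisfying \eqref{ric}, and let $f:M\rightarrow N$ have degree $d\geq 1$. If
\begin{equation}\label{gap}
\vol_{g}M\leq d\vol N+e^{\alpha R},
\end{equation}
then $f$ is homotopic to a smooth covering map.
\end{theorem}

Nothing is assumed on the degree, on the diameters, or on the injectivity radius of $M$. The bound is optimal up to the value of $\alpha$, cf.\ Remark \ref{sharp}.

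Recall that Gromov's minimal volume $\MinVol(M)$ is the infimum of the volumes of metrics with sectional curvature $|K|\leq 1$, cf.\ \cite{Gr}. In every dimension there are closed hyperbolic manifolds of arbitrarily large volume with
\begin{equation}\label{log}
R\geq c_{0}\log\vol N
\end{equation}
for a fixed $c_{0}>0$, for example congruence covers of a standard arithmetic manifold \cite{Mu}. For these, the gap is a power of the volume.

\begin{corollary}\label{minvol}
Let $N$ be as in Theorem \ref{main} and satisfy \eqref{log}. If $M$ admits a map of degree one to $N$ and is not diffeomorphic to $N$, then
$$\MinVol(M)\geq \MinVol(N)+(\vol N)^{\alpha c_{0}}.$$
Similarly, $\MinVol(N\# N)\geq 2\MinVol(N)+(\vol N)^{\alpha c_{0}}$.
\end{corollary}

This applies in particular to the exotic smooth structures of \cite{FJ}. In dimension 4, Theorem \ref{main} adds an exponential term to the obstruction to Einstein metrics given by \cite{BCG} and Sambusetti \cite{Sa}.

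\begin{corollary}\label{einstein}
Let $N$ be as in Theorem \ref{main}, with $n=4$. If a closed Einstein 4-manifold $(M,g)$ admits a map of degree $d\geq1$ to $N$, then either $g$ is hyperbolic up to scale and the map is homotopic to a covering, or
$$\chi(M)-\tfrac{3}{2}|{\rm sign}(M)|\geq d\chi(N)+\tfrac{3}{4\pi^{2}}e^{\alpha R}.$$
\end{corollary}

The proof of Theorem \ref{main} compares two inequalities. A ball of radius $t$ in $\HH$ has perimeter $(n-1)$ times its volume, plus a positive term of order $e^{(n-3)t}$. The bound \eqref{ric} says that this term is no larger for balls in $M$, while the isoperimetric inequality says that it is no smaller for their images under the natural map of \cite{BCG}. When the excess is much less than $e^{(n-3)t}$, both inequalities must be almost sharp. A similar comparison, with the Sobolev inequality at infinity, underlies the rigidity results for asymptotically hyperbolic manifolds in \cite{ST}, \cite{LQS}.

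In \S 2, we prove that large, almost isoperimetric sets are almost round. The natural map distorts area by the square root of its volume defect, which is too much for the comparison above. In \S 3, we build the map from harmonic measures and derive a conservation law which removes this linear error. A second difficulty is that short loops in $M$ may map to very long loops in $N$, so that the image of a ball need not lift to $\HH$. This is handled in \S 4, by replacing balls with sublevel sets of a convex combination of the distance functions of $M$ and $N$. The results above are then proved in \S 5.

Throughout, $M$ and $N$ are connected and oriented, $n\geq 4$, and $c$, $C$ denote positive constants depending only on $n$, unless other dependence is indicated.

\section{Hyperbolic Space: Large Isoperimetric Sets.}

Let $V(r)$ be the volume of an $r$-ball in $\HH$. For a bounded set $U\subset\HH$ of finite perimeter, put $\cD(U)={\rm Per}(U)-(n-1)\vol U$. If $(r,\theta)$ are polar coordinates about a point $y$, the divergence theorem for $\partial_{r}$ gives
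\begin{equation}\label{split}
\cD(U)=(n-1)\int_{U}(\coth r-1)+\cT(U),\qquad \cT(U)=\int_{\partial U}(1-\nu_{r}),
\end{equation}
where $\nu_{r}$ is the radial component of the outer normal. Let $D(v)$ be the value of $\cD$ on a ball of volume $v$. The isoperimetric inequality states that $\cD(U)\geq D(\vol U)$. By \eqref{split}, $D$ is increasing and concave, $D(0)=0$, and
\begin{equation}\label{asym}
D(v)\sim c\,v^{\gamma}\ \ {\rm as}\ v\rightarrow\infty,\qquad \gamma=\tfrac{n-3}{n-1}.
\end{equation}
Thus $D(V(r))$ is comparable to $e^{-2r}V(r)$ for large $r$. If $m$ is an integer-valued $BV$ function of compact support, with $\int m>0$, and $U_{j}=\{m\geq j\}$, then the coarea formula and concavity give
\begin{equation}\label{mult}
\int|\nabla m|-(n-1)\int m\ \geq\ \sum_{j\geq1}\cD(U_{j})\ \geq\ \frac{D(\vol U_{1})}{\vol U_{1}}\int m .
\end{equation}

We also need the sharp Sobolev inequality on $S^{n-1}$, \cite{Au}, \cite{Lie}. With $d\theta$ the round probability measure, it states that for $u\geq 0$ in $H^{1}$,
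\begin{equation}\label{sob}
{\mathcal E}(u):=\int\Big(u^{2}+\frac{4}{(n-1)(n-3)}|\nabla u|^{2}\Big)d\theta\geq\Big(\int u^{2/\gamma}d\theta\Big)^{\gamma}.
\end{equation}
If both sides equal $1$, then $u=(\cosh a-\sinh a\,\langle\theta,\theta_{0}\rangle)^{-\kappa}$ for some $a\geq 0$ and $\theta_{0}\in S^{n-1}$, where $\kappa=\frac{n-3}{2}$.

The following result is proved by a concentration-compactness argument, in the manner of Lions \cite{Lio}.

\begin{proposition}\label{stab}
Let $U_{i}\subset\HH$ be bounded sets of finite perimeter with $\vol U_{i}=V(r_{i})$, $r_{i}\rightarrow\infty$. Suppose that, for some fixed $y$, $K_{0}$ and $\eta>0$,
$$\cD(U_{i})\leq(1+o(1))D(V(r_{i})),\qquad \vol\big(U_{i}\cap B(y,r_{i}+K_{0})\big)\geq\eta V(r_{i}).$$
Then there is $y'\in\HH$ such that, in a subsequence, $\vol(U_{i}\triangle B(y',r_{i}))=o(V(r_{i}))$.
\end{proposition}

\pf Write $V_{i}=V(r_{i})$, $D_{i}=D(V_{i})$, and use polar coordinates about $y$. We pass to subsequences freely, so that all limits below exist. Let
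$$v=\lim_{K\rightarrow\infty}\lim_{i\rightarrow\infty}V_{i}^{-1}\vol\big(U_{i}\setminus B(y,r_{i}+K)\big)\leq 1-\eta .$$
Fix an integer $K\geq 1$, and let $\cT_{i}^{in}$, $\cT_{i}^{out}$ be the contributions to $\cT(U_{i})$ of the regions $r<r_{i}+K$ and $r>r_{i}+K$.

Consider first the inner region. Put $U_{i}^{K}=(U_{i}\cup B(y,r_{i}-K))\cap B(y,r_{i}+K)$. The new parts of the boundary have $\nu_{r}=1$, so $\cT(U_{i}^{K})\leq\cT_{i}^{in}$. Let $\phi(r)=e^{\kappa(r-r_{i})}$ and
$$u_{i}^{K}(\theta)=\int_{0}^{\infty}1_{U_{i}^{K}}(r,\theta)\,\phi'(r)\,dr .$$
For a smooth vector field $\xi$ on $S^{n-1}$, apply the divergence theorem to $\phi'(r)\sinh^{1-n}r\cdot\xi$. The tangential part of $\nu$ has length at most $(2(1-\nu_{r}))^{1/2}$, so by the Cauchy-Schwarz inequality,
$$\Big(|S^{n-1}|\int u_{i}^{K}\dv\xi\,d\theta\Big)^{2}\leq 2\cT_{i}^{in}\cdot\sup_{|r-r_{i}|\leq K}\frac{\phi'(r)^{2}}{\sinh^{2\kappa}r}\cdot\int_{\partial U_{i}^{K}}\frac{|\xi(\theta)|^{2}}{\sinh^{n-1}r}.$$
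In the last integral, write $1=\nu_{r}+(1-\nu_{r})$. The first term gives exactly $|S^{n-1}|\int|\xi|^{2}d\theta$. The second gives $o(1)\sup|\xi|^{2}$, since $\cT_{i}^{in}=O(e^{(n-3)r_{i}})$. As $D_{i}\sim\frac{n-1}{n-3}2^{2-n}|S^{n-1}|e^{(n-3)r_{i}}$, we obtain
$$\Big(\int u_{i}^{K}\dv\xi\,d\theta\Big)^{2}\leq\frac{(n-1)(n-3)}{4}\,\frac{\cT_{i}^{in}}{D_{i}}\int|\xi|^{2}d\theta+o(1)\sup|\xi|^{2}.$$
Hence $u_{i}^{K}$ is bounded in $BV\cap L^{\infty}$ and converges in $L^{1}$ to some $u^{K}\in H^{1}$.

If a ray from $y$ meets $U_{i}^{K}$ in a set other than an interval, it crosses the boundary at a point where $\nu_{r}\leq0$. Such rays have measure $O(e^{-(n-1)(r_{i}-K)}\cT_{i}^{in})=o(1)$. Thus $U_{i}^{K}$ agrees with $\{\phi(r)<u^{K}(\theta)\}$ up to volume $o(V_{i})$. It follows that the $u^{K}$ are the truncations to $[e^{-\kappa K},e^{\kappa K}]$ of a single function $u\geq0$, that $\int u^{2/\gamma}d\theta=1-v$, and that
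\begin{equation}\label{inner}
\lim_{i}D_{i}^{-1}\Big((n-1)\int_{U_{i}}(\coth r-1)+\cT_{i}^{in}\Big)\geq{\mathcal E}(u^{K})-e^{-2\kappa K}.
\end{equation}

Next consider the outer region. Map $\{r>r_{i}+K\}$ onto $\HH\setminus\{y\}$ by $(r,\theta)\mapsto(\tilde r,\theta)$, where
$$\int_{0}^{\tilde r}\sinh^{\kappa}=\int_{r_{i}+K}^{r}\sinh^{\kappa},$$
and let $\widetilde U_{i}$ be the image of the part of $U_{i}$ in this region. Put $\lambda=(\sinh\tilde r/\sinh r)^{n-1}<1$. The map multiplies the radial component $a$ of a vector area element by $\lambda$, and the tangential component $b$ by $\lambda^{1/2}$. Since
$$\sqrt{\lambda^{2}a^{2}+\lambda b^{2}}-\lambda a\leq\sqrt{a^{2}+b^{2}}-a$$
for either sign of $a$, we have $\cT(\widetilde U_{i})\leq\cT_{i}^{out}$. The Jacobian of the map tends to $1$ as $r-r_{i}-K\rightarrow\infty$, uniformly in $i$, so $\vol\widetilde U_{i}\geq(v-o(1))V_{i}$. Also $\coth\tilde r-1\leq\sinh^{-2}\tilde r$ and $\sinh^{2\kappa}\tilde r\,d\tilde r\leq\sinh^{2\kappa}r\,dr$, which gives
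$$\int_{\widetilde U_{i}}(\coth\tilde r-1)\leq\sinh^{-2}(r_{i}+K)\,V_{i}\leq Ce^{-2K}D_{i}.$$
By \eqref{split}, \eqref{asym} and the isoperimetric inequality for $\widetilde U_{i}$,
\begin{equation}\label{outer}
\lim_{i}D_{i}^{-1}\cT_{i}^{out}\geq v^{\gamma}-Ce^{-2K}.
\end{equation}

Add \eqref{inner} and \eqref{outer} and let $K\rightarrow\infty$. Then $u\in H^{1}$ and, by \eqref{sob},
$$1\geq{\mathcal E}(u)+v^{\gamma}\geq(1-v)^{\gamma}+v^{\gamma}.$$
Since $0<\gamma<1$ and $v<1$, this forces $v=0$, and $u$ is one of the extremals above. Let $y'$ have polar coordinates $(a,\theta_{0})$. The distance from $(r,\theta)$ to $y'$ is $r+\log(\cosh a-\sinh a\langle\theta,\theta_{0}\rangle)+o(1)$ as $r\rightarrow\infty$. Hence $\{\phi<u\}$ agrees with $B(y',r_{i})$ up to volume $o(V_{i})$.
\epf

\section{The Natural Map: A Conservation Law.}

In this section, $f:M\rightarrow N$ is any map of degree $d\geq1$, and $g$ satisfies \eqref{ric}. Put
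$$\Lambda=1+\vol M-d\vol N.$$
Let $\wM$ be the cover of $M$ corresponding to $\ker f_{*}$. Its deck group $\Gamma=f_{*}\pi_{1}(M)$ has finite index in $\pi_{1}(N)$, so $f$ lifts to an equivariant quasi-isometry $\wM\rightarrow\HH$. Thus $\wM$ is Gromov hyperbolic, with boundary $\partial\HH$. It has bounded geometry, and the bottom of its spectrum is positive, since $\Gamma$ is non-amenable \cite{Br}. On such a manifold the Dirichlet problem at infinity is solvable, \cite{An}, \cite{HLV}. Hence there is an equivariant family of probability measures $\mu_{x}$ on $\partial\HH$, $x\in\wM$, such that
$$u_{\psi}(x)=\int\psi\,d\mu_{x}$$
is the harmonic extension of $\psi\in C^{0}(\partial\HH)$.

The measures $\mu_{x}$ have no atoms. Indeed, the mass of the largest atom is a continuous function on $M$, by the Harnack inequality. If its maximum were positive, one of the harmonic functions $\mu_{x}(\{\theta\})$ would be a positive constant, although it tends to $0$ at every boundary point other than $\theta$.

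Fix $x_{0}$. By martingale convergence and the Harnack inequality, the density $K(x,\theta)=\frac{d\mu_{x}}{d\mu_{x_{0}}}(\theta)$ may be chosen positive and harmonic in $x$, for almost every $\theta$. The sharp form of Yau's gradient estimate \cite{LiW} states that $|\nabla\log u|\leq n-1$ for positive harmonic functions $u$ on a complete manifold satisfying \eqref{ric}. Thus
$$a=\tfrac{1}{n-1}\nabla\log K\quad{\rm satisfies}\quad|a|\leq1.$$

Write $\E$ for integration in $\theta$ with respect to $\mu_{x}$. Let $F(x)\in\HH$ be the barycenter of $\mu_{x}$, as in \cite{DE}, \cite{BCG}. This is the unique point for which $\E b=0$, where $b=b(F(x),\theta)$ is the unit vector at $F(x)$ pointing to $\theta$. The map $F$ is smooth and equivariant. It descends to a map $M\rightarrow N$ homotopic to $f$, also denoted $F$. Put
$$A=dF,\qquad \delta=1-\det A,\qquad{\rm so\ that}\quad\int_{M}\delta=\Lambda-1.$$

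For any tensor $\varphi(x,\theta)$, the harmonicity of $K$ gives the two rules
\begin{equation}\label{rules}
\nabla_{v}\E[\varphi]=\E[\nabla_{v}\varphi]+(n-1)\E[\langle a,v\rangle\varphi],\qquad\dv\E[\varphi\otimes a]=\E[\nabla_{a}\varphi].
\end{equation}
Here divergences are taken in the last index. In particular $\E a=0$. One also has $\nabla_{v}b=-Av+\langle Av,b\rangle b$. Define the following tensors, all of which descend to $M$:
$$G=\E[a\otimes a],\quad L=\E[b\otimes a],\quad H=\E[b\otimes b],\quad h=H-\tfrac{1}{n}I,\quad S=\E[b\otimes b\otimes b].$$
Differentiating $\E b=0$ gives
\begin{equation}\label{bary}
(I-H)A=(n-1)L.
\end{equation}
On the open set $\cG=\{|h|<\frac14\}$ one has $H\leq\frac12 I$, so $|A|\leq C$ by \eqref{bary}, and $|\nabla h|\leq C$ by \eqref{rules}.

Let $A=O(I+k)$ be a polar decomposition, with $O$ a linear isometry and $k$ symmetric. In pointwise estimates, we identify $T_{x}M$ with $T_{F(x)}N$ by $O$. Neither $O$ nor $k$ will be differentiated. The first lemma is a quantitative form of the Jacobian estimate of \cite{BCG}; compare \cite{BBCG}.

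\begin{lemma}\label{point}
On $M$, one has $|\det A|\leq1$ and $|h|^{2}+(1-\tr G)\leq C\delta$. On $\cG$,
$$|k|^{2}+|\tr k|+|nG-I|^{2}+\E|a-b|^{2}\leq C\delta .$$
\end{lemma}

\pf By the Cauchy-Schwarz inequality, $L=H^{1/2}\Theta G^{1/2}$ with $\|\Theta\|\leq1$. Hence
$$\det A=\frac{(n-1)^{n}\det H^{1/2}}{n^{n/2}\det(I-H)}\cdot\det(nG)^{1/2}\cdot\det\Theta .$$
Since $\tr H=1$, the first factor is at most $1-c|h|^{2}$, by \cite[Prop.\ B.5]{BCG}. The second is at most $(\tr G)^{n/2}\leq1$. Thus $|\det A|\leq1$.

All quantities to be estimated are bounded, so we may assume that $\delta$ is small. Each of the three factors is then at least $1-\delta$. This gives the bounds on $h$ and $1-\tr G$. The eigenvalues $x_{j}$ of $nG$ satisfy $\sum(x_{j}-1-\log x_{j})\leq C\delta$, which gives the bound on $nG-I$. Further, $\Theta$ is within $C\delta$ of an orientation-preserving isometry $O_{1}$, and so
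$$\E|H^{-1/2}b-O_{1}G^{-1/2}a|^{2}=2n-2\langle\Theta,O_{1}\rangle\leq C\delta .$$
By \eqref{bary}, $A$ is within $C\sqrt{\delta}$ of $O_{1}$, and hence so is $O$. This bounds $k$ and $a-b$. Finally, $1-\delta=\det(I+k)$ differs from $1+\tr k$ by at most $C|k|^{2}$.
\epf

Fix a smooth function $\zeta$ of $|h|^{2}$, with $0\leq\zeta\leq1$, supported in $\cG$ and equal to $1$ where $|h|\leq\frac18$. Since $\delta\geq c$ where $|h|\geq\frac1{16}$,
\begin{equation}\label{cut}
(1-\zeta)+|\nabla\zeta|\leq C\delta .
\end{equation}

The next lemma begins with the Bochner formula for positive harmonic functions, used for rigidity in \cite{Wa}, \cite{LeW}.

\begin{lemma}\label{energy}
The function $w=\delta+\zeta(|S|^{2}+|\nabla A|^{2})$ satisfies $\int_{M}w\leq C\Lambda$.
\end{lemma}

\pf Let $\Xi=\nabla a+|a|^{2}g-a\otimes a$. Since $\dv a=-(n-1)|a|^{2}$,
$$|\Xi|^{2}=|\nabla a|^{2}-(n-1)|a|^{4}-\langle a,\nabla|a|^{2}\rangle .$$
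The Bochner formula gives $\Delta\tr G=2\E[|\nabla a|^{2}+Ric(a,a)]$, while $\E\langle a,\nabla|a|^{2}\rangle$ is a divergence by \eqref{rules}. Integrating over $M$ and using \eqref{ric},
\begin{equation}\label{xi}
\int_{M}\E|\Xi|^{2}\leq(n-1)\int_{M}\E\big[|a|^{2}(1-|a|^{2})\big]\leq(n-1)\int_{M}(1-\tr G)\leq C\Lambda .
\end{equation}

From now on we work on $\cG$. By \eqref{rules}, $\E b=0$ and Lemma \ref{point},
\begin{equation}\label{dh}
\nabla_{v}h=\E\big[(2\langle Av,b\rangle+(n-1)\langle a,v\rangle)\,b\otimes b\big]=(n+1)S(\cdot,\cdot,v)+O(\sqrt\delta)
\end{equation}
for unit vectors $v$. Let $S'=\E[b\otimes b\otimes a]=S+O(\sqrt\delta)$. Since $|\nabla_{a}b|\leq|Aa-b|$, we have $\dv S'=O(\sqrt\delta)$. Integration by parts, with $|h|\leq C\sqrt{\delta}$ and \eqref{cut}, gives $|\int\zeta\langle\nabla h,S'\rangle|\leq C\Lambda$. By \eqref{dh}, $\langle\nabla h,S'\rangle\geq|S|^{2}-C\delta$. Hence $\int\zeta|S|^{2}\leq C\Lambda$.

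Similarly, using $\E a=\E b=0$,
$$\nabla_{v}L=\E\big[(\langle Av,b\rangle+n\langle a,v\rangle)\,b\otimes a\big]+\E\big[(1-|a|^{2})b\big]\otimes v+\E[b\otimes\Xi v].$$
Differentiating \eqref{bary} now gives $|\nabla A|^{2}\leq C(|S|^{2}+\delta+\E|\Xi|^{2})$, and the result follows from \eqref{xi}.
\epf

Let $\cof A$ be the cofactor of $A$, so that $A(\cof A)^{*}=(\det A)I$. On $\cG$, $\cof A=I-k+O(\delta)$. The Piola identity states that $\dv\cof A=0$. Equivalently, for any vector field $Z$ on $\HH$,
\begin{equation}\label{piola}
\dv\big((\cof A)^{*}Z\big)=\det A\cdot(\dv Z)\circ F .
\end{equation}
This identity is a standard tool in rigidity estimates for almost isometries, cf.\ \cite{FJM}. The following result says that for our map, the strain $k$ is itself divergence-free, up to errors which are quadratic.

\begin{proposition}\label{conserve}
There is a smooth section $T$ of ${\rm Hom}(TM,F^{*}TN)$ such that $T=k+O(\delta)$ on $\cG$ and $|\dv(\zeta T)|\leq Cw$ on $M$.
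\end{proposition}

\pf Put $G'=G+\frac12(1-\tr G)I$, and define $T$ by
$$2nT=n(n+1)L-A(nG'-I)-(n+1)\cof A .$$
On $\cG$, \eqref{bary} gives
$$nL=I+k-\tfrac{n}{n-1}h+O(\delta).$$
Since $\E[(a-b)\otimes(a-b)]=O(\delta)$, one has $G'=L+L^{*}-H+O(\delta)$, and so
$$nG'-I=2k-\tfrac{n(n+1)}{n-1}h+O(\delta).$$
On substitution the terms in $h$ cancel, and $T=k+O(\delta)$.

Next, by \eqref{rules},
$$\dv L=\E[\nabla_{a}b]=\E\big[(\langle Aa,b\rangle-1)b\big],\qquad\dv G'=\tfrac{n-1}{2}\E\big[(1-|a|^{2})a\big].$$
For the second formula, note that $\dv G=\frac12\E[\nabla|a|^{2}]$ because $\nabla a$ is symmetric, while $\nabla\tr G=\E[\nabla|a|^{2}]+(n-1)\E[|a|^{2}a]$. Thus $\dv G'=O(\delta)$. Write
$$\langle Aa,b\rangle-1=k(b,b)+k(a-b,b)-(1-\langle a,b\rangle).$$
The last bracket is non-negative, with mean $\frac12(\E|a-b|^{2}+1-\tr G)=O(\delta)$. Hence $|\dv L|\leq|k||S|+C\delta$. With the Piola identity, this gives $|\dv T|\leq C(\delta+\sqrt\delta|S|+\sqrt\delta|\nabla A|)$ on $\cG$. The result follows from \eqref{cut}.
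\epf

\section{The Natural Map: Images of Large Balls.}

We now consider a sequence $f_{i}:(M_{i},g_{i})\rightarrow N_{i}$ as in \S 3, where $N_{i}$ has injectivity radius $R_{i}\geq i$ and the excess is at most $e^{R_{i}/i}$. The index $i$ is usually omitted, and $o(1)$ refers to $i\rightarrow\infty$. Put
\begin{equation}\label{scales}
t=R/\sqrt{i},\qquad\eps=2t/R,\qquad V=V(t).
\end{equation}
Then $t\rightarrow\infty$, $\eps\rightarrow0$ and $t^{3}\Lambda=e^{o(t)}$. In particular $t^{3}\Lambda=o(D(V))$. All balls in the domain are taken in $\wM$, and $\|\cdot\|$ denotes the total variation of a measure.

Given $p\in\wM$ and $y\in\HH$, let $\rho$ be the distance to $p$, and let $\beta=\log(2\cosh d(y,\cdot))$. This is a smooth substitute for the distance to $y$. Its gradient $Z=\nabla\beta$ satisfies $|Z|<1$ and $\nabla Z=I-Z\otimes Z$. Define
$$\tau=(1-\eps)\rho+\eps\,\beta\circ F,\qquad\Omega_{s}=\{\tau<s\}\subset\wM,\qquad 0\leq s\leq2t,$$
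$$W(s)=\vol\Omega_{s},\qquad J(s)=(n-1)\int_{\Omega_{s}}(\coth\rho-1).$$

The purpose of the second term in $\tau$ is that $F(\Omega_{s})\subset B(y,R)$. The $\Gamma$-translates of this ball are disjoint, so $\Omega_{s}$ projects injectively to $M$. By Lemma \ref{energy},
\begin{equation}\label{inj}
\int_{\Omega_{s}}w\leq C\Lambda .
\end{equation}
On the other hand, the Bishop inequality gives
\begin{equation}\label{rearr}
J(s)=\int_{0}^{\infty}\frac{n-1}{\sinh^{2}r}\vol\big(\Omega_{s}\cap B(p,r)\big)dr\leq\int_{0}^{\infty}\frac{n-1}{\sinh^{2}r}\min\{V(r),W(s)\}\,dr=D(W(s)).
\end{equation}

Let $\nu=\nabla\rho$, regard $Z$ as a vector tangent to $\wM$ by means of $O$, and put $q=1-\langle\nu,Z\rangle$. Then $|\nu-Z|^{2}\leq2q$ and $1-|Z|^{2}\leq2q$.

\begin{lemma}\label{perim}
For any $p$ and $y$, there are $s\in[t+t^{-1},t+2t^{-1}]$ and an integer-valued $BV$ function $m$ of compact support on $\HH$ such that
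\begin{equation}\label{push}
\|F_{*}(\vol|_{\Omega_{s}})-m\vol\|\leq C\Lambda,\qquad\int|m|\leq W(s),
\end{equation}
\begin{equation}\label{per}
\int|\nabla m|\leq(n-1)W(s)+(1+o(1))J(s)+Ct^{3}\Lambda,
\end{equation}
\begin{equation}\label{angle}
\int_{\Omega_{s}}\zeta q\leq C(tJ(s)+t^{3}\Lambda).
\end{equation}
\end{lemma}

\pf For a function $\varphi$, write $[\varphi]=\frac{d}{ds}\int_{\Omega_{s}}\varphi$. On $\cG$,
$$\nabla\tau=(1-\eps)\nu+\eps(Z+kZ)$$
has length at least $\frac12$ almost everywhere. Hence $\int_{\Omega_{s}}\varphi$ is absolutely continuous in $s$ when $\varphi$ is supported in $\cG$. Testing against Lipschitz functions of $\tau$ gives, for almost every $s$, the flux formula $[\langle X,\nabla\tau\rangle]=\int_{\Omega_{s}}\dv X$. We apply this to three vector fields.

First take $X=\zeta\nu$. The Laplacian comparison theorem, which holds in the sense of distributions, and \eqref{cut} give
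\begin{equation}\label{f1}
[\zeta\langle\nu,\nabla\tau\rangle]\leq(n-1)W+J+C\Lambda .
\end{equation}

Second, take $X=\zeta X_{0}$, where $X_{0}=(\cof A)^{*}Z=Z-kZ+O(\delta)$. By \eqref{piola}, $\dv X_{0}=(1-\delta)(n-|Z|^{2})$, so
\begin{equation}\label{f2}
[\zeta\langle X_{0},\nabla\tau\rangle]\geq(n-1)W-C\Lambda .
\end{equation}
The two integrands are
\begin{align}
\langle\nu,\nabla\tau\rangle&=1-\eps q+\eps k(Z,\nu),\label{i1}\\
\langle X_{0},\nabla\tau\rangle&=(1-\eps)\big(1-q-k(Z,\nu)\big)+\eps|Z|^{2}+O(\delta).\label{i2}
\end{align}
Let $\ell=[\zeta k(Z,\nu)]$; this is the linear error referred to in \S 1. Subtracting \eqref{f2} from \eqref{f1},
\begin{equation}\label{qq}
(1-2\eps)[\zeta q]\leq J+|\ell|+C(\Lambda+[w]).
\end{equation}

Third, let $X_{1}=\zeta T^{*}Z$. Proposition \ref{conserve} and $\tr k=O(\delta)$ give
$$\dv X_{1}=-\zeta k(Z,Z)+O(w),\qquad\langle X_{1},\nabla\tau\rangle=\zeta k(Z,\nu)+O(w+\zeta\sqrt{\delta q}).$$
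The sum of these two expressions is $O(w+\zeta\sqrt{\delta q})$, and this bounds the divergence of $e^{\tau-s}X_{1}$ on $\Omega_{s}$. Apply the flux formula to this field and use $\sqrt{\delta q}\leq t^{-2}q+t^{2}\delta$. With $Q(s)=\int_{\Omega_{s}}\zeta q$, the result is
\begin{equation}\label{ll}
|\ell|\leq Ct^{-2}([\zeta q]+Q)+Ct^{2}(\Lambda+[w]).
\end{equation}

By \eqref{qq} and \eqref{ll}, $Q'\leq C(J+t^{-2}Q+t^{2}\Lambda+t^{2}[w])$. Since $J$ and $Q$ are increasing, integration over $[0,s]$ gives \eqref{angle} for all $s\leq2t$. By \eqref{inj}, we may now choose $s\in[t+t^{-1},t+2t^{-1}]$ with $[w]\leq Ct\Lambda$, outside the exceptional null sets. For this $s$,
\begin{equation}\label{slice}
[\zeta q]\leq C(J+t^{3}\Lambda),\qquad|\ell|\leq C(t^{-1}J+t^{3}\Lambda).
\end{equation}

To estimate the area of the image of $\{\tau=s\}$, consider
$$v=(\cof A)\nabla\tau=(1-\eps)(\nu-k\nu)+\eps Z+O(\delta).$$
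Since $|v|\leq\langle v,\nu\rangle+\frac12|v-\nu|^{2}$, comparison with \eqref{i1} gives
$$|v|\leq\langle\nu,\nabla\tau\rangle-k(Z,\nu)+C(\eps^{2}q+\sqrt{\delta q}+\delta).$$
By \eqref{f1} and \eqref{slice}, $[\zeta|v|]$ is bounded by the right side of \eqref{per}.

Finally, as in \cite{So}, we remove the region where $F$ is not controlled. By the coarea formula, there is a regular value $c_{1}\in(\frac1{16},\frac18)$ of $|h|$ whose level set in $M$ has area at most $C\Lambda$. Let $m$ count with signs the preimages under $F$ in $\Omega'=\Omega_{s}\cap\{|h|<c_{1}\}$. Then $m\vol=F_{*}(\det A\cdot\vol|_{\Omega'})$, and \eqref{push} follows from Lemma \ref{point} and \eqref{inj}. The total variation $\int|\nabla m|$ is at most the area of $F(\partial\Omega')$, counted with multiplicity. This is at most $[\zeta|v|]+C\Lambda$, which proves \eqref{per}.
\epf

To measure how close $F(B(p,t))$ is to a ball, define
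$$\omega(p)=V^{-1}\sup_{y\in\HH}\vol\big(B(p,t)\cap F^{-1}(B(y,t))\big)\in[0,1].$$
This is a continuous function of $p$. The main point is that any positive lower bound on $\omega$ improves itself. When comparing measures on $\partial\HH$ along the sequence, we always move the relevant base point to a fixed point of $\HH$ by an isometry.

\begin{proposition}\label{improve}
Suppose that $p=p_{i}$ satisfies $\omega(p)\geq\eta$, for some fixed $\eta>0$. Then
\begin{equation}\label{round}
\vol B(p,t)=(1-o(1))V,\qquad\|F_{*}(\vol|_{B(p,t)})-\vol|_{B(F(p),t)}\|=o(V),
\end{equation}
and $\mu_{p}$ converges weakly to the visual measure of $F(p)$. In particular $\omega(p)\rightarrow1$.
\end{proposition}

\pf It suffices to prove this for a subsequence of any given subsequence. Constants may depend on $\eta$. Choose $y$ realizing at least half of the supremum $\omega(p)$, and let $s$ and $m$ be given by Lemma \ref{perim}. Write $\Omega$, $W$, $J$ for $\Omega_{s}$, $W(s)$, $J(s)$. Since $\Omega$ contains $B(p,t)\cap F^{-1}(B(y,t))$, we have $W\geq\eta V/2$, and so $t^{3}\Lambda=o(D(W))$.

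\smallskip
{\bf (i).} Let $U=\{m\geq1\}$. By \eqref{mult}, \eqref{push}, \eqref{per} and \eqref{rearr},
$$\frac{D(\vol U)}{\vol U}(W-C\Lambda)\leq\sum_{j\geq 1}\cD(\{m\geq j\})\leq J+o(D(W))\leq(1+o(1))D(W).$$
As $\vol U\leq W$, \eqref{asym} implies that $\vol U=(1-o(1))W$. It follows that
\begin{equation}\label{near}
\|F_{*}(\vol|_{\Omega})-\vol|_{U}\|=o(W),\quad\cD(U)\leq(1+o(1))D(\vol U),\quad J\geq(1-o(1))D(W).
\end{equation}

A point of $\Omega$ with $\rho\geq s+\sqrt\eps$ has $\beta\circ F<s-(1-\eps)/\sqrt\eps$. Such points map into a ball of volume $o(V)$, and so have volume $o(W)$ by \eqref{near}. Thus $W\leq(1+o(1))V$. Writing $\vol U=V(r)$, we have $t-C\leq r\leq t+o(1)$ and $\vol(U\cap B(y,t))\geq cV$. By Proposition \ref{stab}, $U$ agrees with a ball $B(y',r)$ up to volume $o(V)$, where $d(y,y')$ is bounded along the subsequence.

\smallskip
{\bf (ii).} We claim that $r=t+o(1)$. For fixed $\sigma>0$, the difference of the two sides of \eqref{rearr} is at least
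$$c(\sigma)e^{-2r}\vol\big(\Omega\setminus B(p,r+\sigma)\big),$$
as one sees from the radii in $[r+\sigma/2,r+\sigma]$. By \eqref{near}, this difference is $o(e^{-2r}V)$. Hence, apart from a set of volume $o(V)$, the points of $\Omega$ satisfy $\rho\leq r+o(1)$. By (i) they also satisfy $\beta\circ F\leq r+O(1)$, and therefore $\tau\leq r+o(1)$. On the other hand, \eqref{f2} gives $W'\geq cW-C\Lambda$ almost everywhere on $[0,2t]$. If $s-r$ were bounded below by a positive constant, a definite fraction of $\Omega$ would therefore have $\tau\geq(r+s)/2$. This proves the claim.

Consequently $\Omega$ agrees with $B(p,t)$ up to volume $o(V)$, and \eqref{round} holds with $y'$ in place of $F(p)$.

\smallskip
{\bf (iii).} It remains to identify $\mu_{p}$. Fix a smooth function $\psi$ on $\partial\HH$. Extend it to a smooth function $\bar\psi$ on $\HH$ which is constant along rays from $y$ outside $B(y,1)$, and put $\Phi=u_{\psi}-\bar\psi\circ F$. As $x'\rightarrow\infty$ in $\HH$,
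$$(\psi(\theta)-\bar\psi(x'))\big(1+\langle b(x',\theta),Z(x')\rangle\big)\rightarrow0$$
uniformly in $\theta$, since either $\theta$ is close to $x'$ in the compactification or $b$ is close to $-Z$. Also $AX_{0}=(\det A)Z$, which annihilates $\bar\psi$ outside $B(y,1)$. Hence, at points of $\cG$ whose images are far from $y$,
$$\langle\nabla\Phi,X_{0}\rangle=(n-1)\E\big[(\psi-\bar\psi\circ F)\langle a,X_{0}\rangle\big]=-(n-1)\Phi+o(1)+O(\sqrt\delta).$$
At such points $\dv X_{0}=n-1+o(1)+O(\delta)$, so $\dv(\Phi X_{0})=o(1)+O(\sqrt\delta)$. This divergence is bounded on all of $\cG$, and the part of $\Omega$ mapping into any fixed ball about $y$ has volume $o(V)$. Thus
$$\int_{\Omega}|\dv(\zeta\Phi X_{0})|=o(V).$$

Fix $K\geq 1$, and integrate the flux formula for $\zeta\Phi X_{0}$ over the levels in $[s-K,s]$. By \eqref{i2}, $\langle X_{0},\nabla\tau\rangle=1+O(q+\sqrt\delta)$, and $\int_{\Omega}\zeta q=o(V)$ by \eqref{angle}. It follows that $\int_{\Omega\setminus\Omega_{s-K}}\Phi=o(V)$. Each point of $\Omega_{s-K}$ lies in $B(p,s-K)$ or maps into $B(y,s-K)$, so this set has volume at most $2V(s-K)+o(V)$. Since $K$ is arbitrary, $\int_{\Omega}\Phi=o(V)$. With (ii), this gives
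\begin{equation}\label{mean}
V^{-1}\int_{B(p,t)}u_{\psi}\rightarrow\int\psi\,d\mu^{0}_{y'},
\end{equation}
where $\mu^{0}_{y'}$ is the visual measure of $y'$.

If $\psi\geq0$, Laplacian comparison shows that $V'(r)^{-1}\int_{\partial B(p,r)}u_{\psi}$ is non-increasing in $r$. So the left side of \eqref{mean} is at most $u_{\psi}(p)$. Applying this to $\psi$ and to $\max\psi-\psi$ shows that $\mu_{p}\rightarrow\mu^{0}_{y'}$. The barycenter is continuous at measures without atoms, so $d(F(p),y')\rightarrow0$. This completes the proof.
\epf

\begin{lemma}\label{start}
For $i$ large, there is a point $p\in\wM$ with $\omega(p)\geq c$.
\end{lemma}

\pf By Fubini's theorem and the Bishop-Gromov inequality, the integral over $p\in M$ of the mean value of $\delta$ on $B(p,t+2)$ is at most $\Lambda V(2t+4)/V(t+2)$. Since $\vol M\geq\vol N\geq V(R)$ and $t=o(R)$, there is a point $p$ with
\begin{equation}\label{tiny}
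\int_{B(p,t+2)}\delta\leq e^{-R}\vol B(p,t+2).
\end{equation}
If $|h|\geq\frac18$ at some point of $B(p,t+1)$, then $\delta\geq c$ on a ball of radius $c$ about that point. This ball has relative volume at least $e^{-Ct}$ in $B(p,t+2)$, contrary to \eqref{tiny}. Thus $B(p,t+1)\subset\cG$, and there $\|A\|\leq1+C\sqrt\delta$ in the operator norm.

Choose $s\in[t,t+1]$ such that $\int_{\partial B(p,s)}\sqrt\delta\leq Ce^{-R/2}v$, where $v=\vol B(p,s)$. By the Bishop-Gromov inequality, the image of $\partial B(p,s)$ has area at most
$$\Big(n-1+\frac{D(V(s))}{V(s)}+Ce^{-R/2}\Big)v .$$
Apply \eqref{mult} to the signed multiplicity $m$ of $F|_{B(p,s)}$, for which $(1-Ce^{-R})v\leq\int m\leq\int|m|\leq v$. Since $e^{-R/2}=o(e^{-2t})$, this gives $D(v)/v\leq(1+o(1))D(V(s))/V(s)$. Hence $v=(1-o(1))V(s)$, and all smaller balls about $p$ also have almost maximal volume.

For $x\in B(p,t)$, let $j(x)$ be the integral of $\sqrt\delta$ over the part of a minimal geodesic from $p$ to $x$ where $\rho\geq1$. Then $d(F(p),F(x))\leq\rho(x)+C+Cj(x)$. Comparison of volume elements in polar coordinates gives
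$$\int_{B(p,t)}j\leq CV\int_{B(p,t)}\sqrt\delta\leq CV^{2}e^{-R/2}=o(1).$$
So for a suitable constant $C_{1}$, all of $B(p,t-C_{1})$ except a set of volume $o(1)$ maps into $B(F(p),t)$.
\epf

\begin{corollary}\label{all}
The conclusions of Proposition \ref{improve} hold for every sequence of points $p_{i}\in\wM_{i}$.
\end{corollary}

\pf By Lemma \ref{start} and Proposition \ref{improve}, $\sup\omega\rightarrow1$. Suppose that $\inf\omega\leq\frac12$ for infinitely many $i$. Since $\wM$ is connected, there would then be points with $\omega(p_{i})=\frac23$, contrary to Proposition \ref{improve}. Hence $\omega>\frac12$ everywhere for $i$ large.
\epf

\section{The Volume Gap and its Applications.}

We use three facts from the theory of limits under a lower Ricci curvature bound.

\smallskip
(A). If $(X_{i},p_{i})$ are complete $n$-manifolds satisfying \eqref{ric}, and $\vol B(p_{i},r)\rightarrow V(r)$ for each $r$, then $(X_{i},p_{i})\rightarrow\HH$ in the pointed measured Gromov-Hausdorff topology, \cite{CC1}, \cite{CC2}.

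(B). A locally uniform limit of harmonic functions on such a sequence, or on a sequence converging to ${\mathbb R}^{n}$, is harmonic, and the convergence is strong in $H^{1,2}_{loc}$, \cite{AH}.

(C). There is $\eps_{0}(n)>0$ with the following property. If $X$ is a complete $n$-manifold with $Ric\geq-\eps_{0}$, and a harmonic map $u:B(p,10)\rightarrow{\mathbb R}^{n}$ is an $\eps_{0}$-Gromov-Hausdorff approximation to a Euclidean ball, then $du(p)$ is invertible.

\smallskip\noindent
Statement (C) is the non-degeneracy part of the canonical Reifenberg theorem of Cheeger-Jiang-Naber \cite[Thm.\ 7.10]{CJN}. That theorem is stated for almost splitting maps. By (B) and the Bochner formula, $u$ is such a map on $B(p,2)$.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
If the theorem fails, there is a sequence as in \S 4 for which no $f_{i}$ is homotopic to a smooth covering. Each $F_{i}$ then has a critical point $p_{i}\in\wM_{i}$.

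By Corollary \ref{all}, $\sup|h|\rightarrow0$, so the maps $F_{i}$ are uniformly Lipschitz. Take any base points $x_{i}\in\wM_{i}$, and move $F_{i}(x_{i})$ to a fixed point of $\HH$. By \eqref{round}, the Bishop-Gromov inequality and (A), a subsequence of $F_{i}$ converges to a map $F_{\infty}:\HH\rightarrow\HH$. By Corollary \ref{all}, $u_{\psi}$ converges locally uniformly to $P_{\psi}\circ F_{\infty}$, where $P_{\psi}$ is the Poisson integral of $\psi$. By (B), all these functions are harmonic. Since Poisson integrals provide local coordinates on $\HH$, the map $F_{\infty}$ is smooth.

Letting $\psi$ concentrate at a point $\theta$, we see that the pull-back of each Poisson kernel is harmonic. If $A_{\infty}=dF_{\infty}$, this says that
$$\langle\dv A_{\infty},b\rangle+n|A_{\infty}^{*}b|^{2}-|A_{\infty}|^{2}=0$$
for every unit vector $b$. Separating odd and even parts in $b$, the map $F_{\infty}$ is harmonic and pulls back the metric $g_{0}$ of $\HH$ to $\lambda^{2}g_{0}$, for some function $\lambda\geq0$. Its stress-energy tensor $(1-\frac n2)\lambda^{2}g_{0}$ is divergence-free, so $\lambda$ is constant. Comparing curvatures, $F_{\infty}$ is either constant or an isometry.

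Since the base points were arbitrary, the continuous function
$$x\mapsto\sup\{d(F_{i}(x),F_{i}(x')):\ d(x,x')\leq1\}$$
takes only values close to $0$ or close to $1$, for $i$ large. By connectedness, the same alternative holds on all of $\wM_{i}$. The first would give $F_{i}(B(x,t))\subset B(F_{i}(x),t/2)$, contrary to \eqref{round}. Thus every limit $F_{\infty}$ is an isometry.

Now take $x_{i}=p_{i}$. Let $\psi_{1},\dots,\psi_{n}$ be the components of $b(F_{i}(p_{i}),\cdot)$ in an orthonormal basis, and let $u=(u_{\psi_{1}},\dots,u_{\psi_{n}})$. This map is harmonic, and by \eqref{rules} and \eqref{bary},
\begin{equation}\label{du}
du(p_{i})=(n-1)L=(I-H)A .
\end{equation}
Its limit on $\HH$ is a smooth map whose differential at the base point is $\frac{n-1}{n}$ times an isometry. Hence $\frac{n}{n-1}u$ satisfies the hypothesis of (C) for $i$ large, after rescaling a sufficiently small ball of fixed radius. By \eqref{du}, $A$ is invertible at $p_{i}$, which is a contradiction.
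\epf

\noindent{\bf Proof of Corollary \ref{minvol}.}
A metric with $|K|\leq1$ satisfies \eqref{ric}, and $\MinVol(N)=\vol N$ by \cite{BCG}. A smooth covering of degree one is a diffeomorphism. So Theorem \ref{main} and \eqref{log} give the first statement. For the second, use the natural map $N\#N\rightarrow N$ of degree two. It is not homotopic to a covering, since $N\#N$ is not aspherical.
\epf

\noindent{\bf Proof of Corollary \ref{einstein}.}
The group $\pi_{1}(M)$ has exponential growth, so the Einstein constant is negative, and we may scale so that $Ric_{g}=-3g$. The Chern-Gauss-Bonnet and signature formulas give
$$4\pi^{2}\big(2\chi(M)\pm3\,{\rm sign}(M)\big)=\int_{M}(6+2|W_{\pm}|^{2})\geq6\vol M,$$
where $W_{\pm}$ are the two halves of the Weyl tensor. Also $8\pi^{2}\chi(N)=6\vol N$. If the map is not homotopic to a smooth covering, Theorem \ref{main} gives the stated inequality. Otherwise $\chi(M)=d\chi(N)$, so $\vol M\leq d\vol N$, and $g$ is hyperbolic by the equality case of \cite{BCG}.
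\epf

\begin{remark}\label{sharp}
{\rm {\bf (i).} The term $e^{\alpha R}$ in \eqref{gap} cannot be replaced by any function of superexponential growth. Let $N$ satisfy \eqref{log}, and let $M=N\#(S^{2}\times S^{n-2})$. Gluing a fixed metric into a unit ball of $N$ and rescaling by a fixed factor gives a metric on $M$ with $|K|\leq1$ and volume at most $C\vol N\leq Ce^{R/c_{0}}$. The collapsing map $M\rightarrow N$ has degree one and is not homotopic to a covering.

{\bf (ii).} The proof is by contradiction and gives no value for $\alpha$. It would be interesting to determine the best exponent.

{\bf (iii).} The assumption $n\geq4$ enters through \eqref{asym} and Proposition \ref{stab}. For $n=3$, the function $D(v)$ grows only logarithmically, and the argument does not apply.}
\end{remark}


\end{document}
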